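\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb}
\newcommand{\mcl}{\mathcal}
\newcommand{\frk}{\mathfrak}
\newcommand{\ol}{\overline}
\newcommand{\ep}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\acr}{\text{across }}
\newcommand{\aro}{\text{around }}
\newcommand{\ccM}{\mathbf c_{\mathrm M}}
\newcommand{\Piv}{\mathsf{Piv}}
\newcommand{\Tame}{\mathsf{Tame}}
\newcommand{\Ess}{\mathsf{Ess}}
\newcommand{\Sep}{\mathsf{Sep}}
\newcommand{\Harm}{\mathsf{Harm}}
\newcommand{\Reg}{\mathsf{Reg}}
\newcommand{\Short}{\mathsf{Short}}
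\newcommand{\Walls}{\mathsf{Walls}}

\title{The Liouville quantum gravity metric\\ as the central charge tends to 25}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h$ be the planar Gaussian free field and let $D_h^\xi$ be the Liouville quantum gravity (LQG) metric with parameter $\xi$. We prove that as $\xi\to\infty$, so that the matter central charge tends to 25, the metrics $(D_h^\xi)^{1/\xi}$ converge in probability after a deterministic re-scaling. The limit is a conformally invariant ultrametric, which we describe explicitly: the logarithm of the distance between two points is the lowest level at which they belong to the same excursion cluster of $h$. For the zero-boundary field, LQG metric balls converge to unions of clusters of a critical Brownian loop soup. This answers the question of Ding and Gwynne (2021) of whether the LQG metric has a limit at central charge 25.
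\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $h$ be a whole-plane Gaussian free field (GFF) and let $\xi>0$. The \emph{Liouville quantum gravity (LQG) metric} $D_h^\xi$ is obtained by giving a path $P$ the length $\int_P e^{\xi h_\ep}|dz|$, where $h_\ep$ is a mollification of $h$, then minimizing over paths, re-scaling and sending $\ep\to0$. The re-scaling factor has the form $\ep^{\xi Q-1+o(1)}$, and the exponent $Q=Q(\xi)$ determines the \emph{matter central charge} $\ccM=25-6Q^2$.

The limit was constructed for $\ccM<1$ in~\cite{dddf,gm-uniq} and for every $\xi$ in~\cite{dg-tight,pfeffer,dg-uniq}. In the supercritical phase $\ccM\in(1,25)$ it has a dense set of singular points, which are at infinite distance from everything else. Ding and Gwynne~\cite{dg-conf} showed that outer boundaries of metric balls are nonetheless Jordan curves, and that geodesics are confluent.

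One has $Q(\xi)>0$ for all $\xi$~\cite{dgs} and $Q(\xi)\to0$ as $\xi\to\infty$~\cite{dg-tight}. So the endpoint $\ccM=25$ of the supercritical phase can only be reached by a further limit. In~\cite[Problem 1.10]{dg-uniq}, Ding and Gwynne asked whether $D_h^\xi$, suitably re-scaled, converges in some topology as $\xi\to\infty$, and if not, whether anything can be said about its balls or geodesics. We prove that it converges, and we identify the limit.

The form of the answer is suggested by the convergence of $L^\xi$ norms to the $L^\infty$ norm. The quantity $\xi^{-1}\log(\text{length of }P)$ should become the maximum of $h$ on $P$, so that first passage percolation turns into level set percolation. There are two obstacles. First, $h$ is not a function, and $\ep$ is sent to zero before $\xi$ is sent to infinity. The two-sided estimates for $D_h^\xi$ in the papers above depend on $\xi$ in an uncontrolled way, and they do not give tightness of the re-scaled metrics $(D_h^\xi)^{1/\xi}$. Second, a subsequential limit need not be a function of $h$, and there is no exact formula for $D_h^\xi$ from which to identify it.

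The limit turns out to be built from exactly solvable objects: the excursion clusters of the GFF of Aru, Lupu and Sep\'ulveda~\cite{als-exc}. These are constructed from CLE$_4$ and first passage sets~\cite{als-fps}, and they have the law of the clusters of a critical Brownian loop soup.

Some related limits have been studied. Kavvadias~\cite{kav} proved the continuity of the LQG metric as $\ccM\uparrow1$. Ang and Gwynne~\cite{ag} coupled supercritical LQG surfaces with CLE$_4$. Lupu and Werner~\cite{lw} related extremal heights along paths for the metric graph GFF to a local time pseudo-metric. They conjectured a connection with the conformally invariant metric on CLE$_4$ loops, for which see~\cite{kkmt}. Tightness of crossing heights for the discrete GFF is the subject of~\cite{fx}. To our knowledge there is no earlier convergence result for the LQG metric as $\ccM\to25$.

\subsection{The limiting ultrametric}

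A \emph{continuum} is a compact connected subset of $\BB C$ with more than one point. A \emph{domain} is a bounded Jordan domain with piecewise smooth boundary. Let $h^G$ be a zero-boundary GFF on a domain $G$. By~\cite{als-exc}, $h^G$ is a signed sum of positive measures carried by disjoint continua. These are its positive and negative \emph{clusters} (see Theorem~\ref{thm-als}). We call a continuum \emph{negative} for $h^G$ if it is contained in a negative cluster. By absolute continuity, this also makes sense for $h^G+f$ when $f\in C_c^\infty(G)$.

\begin{defn}\label{def-M}
Fix a countable set $\mcl D\subset C_c^\infty(G)$ which is dense in $C(G)$ for local uniform convergence. For $g\in C(G)$, the \emph{height} of a continuum $K\subset G$ for the field $h^G+g$ is
\[
M_{h^G+g}(K):=\inf\Big\{\max_K(g-f): f\in\mcl D,\ K\text{ is negative for }h^G+f\Big\}.
\]
For the whole-plane GFF $h$, we define $M_h(K)$ by choosing $G\supset K$ and writing $h|_G$ as a zero-boundary GFF plus a harmonic function. We set $D_h^\infty(z,z):=0$ and
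\[
D_h^\infty(z,w):=\inf\big\{e^{M_h(K)}:K\text{ is a continuum containing $z$ and $w$}\big\},\qquad z\ne w.
\]
\end{defn}

One should think of $M_h(K)$ as the maximum of $h$ on $K$.

\begin{prop}\label{prop-limit}
The height does not depend on the choices of $\mcl D$ and $G$, and it is locally determined by $h$. It is conformally invariant: if $\psi:G'\to G$ is a conformal map between domains, then a.s.\ $M_{h\circ\psi}(K)=M_h(\psi(K))$ for all $K\subset G'$. Almost surely, $D_h^\infty$ is a lower semicontinuous ultrametric with values in $[0,\infty]$, for which any two Euclidean disks are at finite distance. Each fixed point is a.s.\ at infinite distance from all other points.
\end{prop}

\subsection{Convergence of the metric and of metric balls}

The metric $D^\xi$ is canonical only up to a deterministic factor. Let $h$ have average zero on the unit circle. In this subsection we choose the factor so that the distances between the circles $\bdy B_2(0)$ and $\bdy B_3(0)$ for $(D_h^\xi)^{1/\xi}$ and for $D_h^\infty$ have the same median.

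We use the topology in which the supercritical metric was constructed. Lower semicontinuous functions $d_n$ on $\BB C\times\BB C$ converge to $d$ if $\liminf d_n(z_n,w_n)\ge d(z,w)$ whenever $(z_n,w_n)\to(z,w)$, and if for each $(z,w)$ some such sequence has $d_n(z_n,w_n)\to d(z,w)$. This topology is separable and metrizable; see~\cite[Section 2.2]{dg-conf}.

\begin{thm}\label{thm-main}
As $\xi\to\infty$, we have $(D_h^\xi)^{1/\xi}\to D_h^\infty$ in probability for the topology on lower semicontinuous functions. Moreover, $D_h^\xi(E_1,E_2)^{1/\xi}\to D_h^\infty(E_1,E_2)$ in probability for any two disjoint closed disks $E_1,E_2$.
\end{thm}

\begin{thm}\label{thm-ball}
Let $h^G$ be a zero-boundary GFF on a domain $G$ and let $E\subset G$ be a closed disk. As $\xi\to\infty$, the ball $\{z\in G:D^\xi_{h^G}(E,z)\le1\}$ converges in probability, for the Euclidean Hausdorff distance, to the union of $E$ and the negative clusters of $h^G$ which meet $E$.
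\end{thm}

By Theorem~\ref{thm-als}, the limiting ball can be sampled as follows. Take the closures of the clusters of a critical Brownian loop soup in $G$, keep each one independently with probability $1/2$, and attach to $E$ the kept clusters which meet it. We center the ball at a disk because a fixed point is singular in the limit.

Both theorems follow from a statement about paths. Write $A^\rho$ for the closed Euclidean $\rho$-neighborhood of a set $A$, and let
\[
L_h^\xi(P):=\xi^{-1}\log\operatorname{len}(P;D_h^\xi).
\]
Let $L_h^\xi(A,B;F)$ be the infimum of $L_h^\xi(P)$ over paths in $F$ from $A$ to $B$. Let $M_h(A,B;F)$ be the infimum of $M_h(K)$ over continua in $F$ which meet $A$ and $B$. A \emph{triple} $(E_1,E_2,F)$ consists of two disjoint closed disks and a compact set containing them.

\begin{thm}\label{thm-paths}
Fix a triple $(E_1,E_2,F)$, a level $u\in\BB R$ and $\rho>0$, and add an independent standard Gaussian constant to $h$. With probability tending to 1 as $\xi\to\infty$, the following hold.
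\begin{enumerate}[(a)]
\item $L_h^\xi(E_1^\rho,E_2^\rho;F^\rho)\le M_h(E_1,E_2;F)+\rho$.
\item Each path $P\subset F$ of Euclidean diameter at least $\rho$ with $L_h^\xi(P)\le u-\rho$ is contained in $K^\rho$ for some continuum $K\subset F^\rho$ with $M_h(K)\le u$.
\end{enumerate}
\end{thm}

Part (b) forces geodesics between two disks to stay near continua of nearly minimal height. We do not prove that the geodesics themselves converge, and our arguments give no rate of convergence.

\subsection{Outline}

Section~\ref{sec-prelim} collects background, and Section~\ref{sec-height} establishes the properties of $M_h$.

In Section~\ref{sec-tight} we prove tightness of $L_h^\xi$, uniformly in $\xi$. As in~\cite{dddf,dg-tight}, we combine a Russo--Seymour--Welsh (RSW) estimate with a variance bound, but here both must be uniform in $\xi$. For the RSW estimate we adapt an argument of Tassion~\cite{tassion}. For the variance we resample the white noise in an order chosen so that most squares are surrounded by annuli which have already been resampled. This plays the role of a low-revealment algorithm~\cite{osss}. See~\cite{muirhead,rivera} for related threshold estimates for Gaussian fields.

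In Section~\ref{sec-compare} we let $\kappa$ be the smallest constant for which $L_h^\xi\le M_h+\kappa$ holds asymptotically. We reduce our theorems to showing that there are no \emph{shortcuts}, i.e., paths for which this bound can be improved. The use of an optimal constant and of bump functions comes from~\cite{gm-uniq,dg-uniq}. In those papers the gains from many shortcuts add up along a geodesic. A maximum has no such additivity. In Section~\ref{sec-enhance} we instead treat shortcuts as an enhancement of level set percolation, in the sense of Aizenman and Grimmett~\cite{aizenman-grimmett}. We show that microscopic shortcuts would lower every macroscopic crossing height by a fixed amount, which contradicts the minimality of $\kappa$.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notational conventions}

Topological notions and diameters are Euclidean. We write $B_r(z)$ for an open disk and $\BB A_{r,r'}(z)$ for an open annulus. A \emph{circuit} in an annular region $A$ is a continuum in $A$ which separates its two boundary components. We write $M_h(\aro A)$ for the infimum of the heights of circuits, and $M_h(\acr A)$ for the infimum of the heights of continua in $\ol A$ which meet both boundary components. We use the same notation for $L_h^\xi$, with paths in place of continua. We always take $\xi\ge1$, and we often omit $\xi$ and $h$ from the notation.

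We use two elementary topological facts.

\medskip\noindent\emph{Cutting.} If a continuum $K$ meets two disjoint closed sets $X$ and $Y$, then $K\setminus(X\cup Y)$ has a connected subset whose closure meets both $X$ and $Y$.

\medskip\noindent\emph{Chaining.} Suppose that a connected set $\Lambda$ is covered by the inner disks of finitely many annuli, each of these disks meets $\Lambda$, and a circuit is given in each annulus. Then some of the circuits have a connected union $\Pi$ such that each point of $\Lambda$ lies on or is surrounded by one of them. In particular, $\Pi$ meets every connected set which meets $\Lambda$ and has larger diameter than all of the annuli.

\medskip
To see the second fact, fill in the circuits and take a minimal subcover of $\Lambda$. If two filled circuits meet and are not nested, then the circuits themselves meet.

\subsection{The LQG metric}

We use the following properties of $D^\xi$. In the first three, $h$ is a whole-plane GFF plus a possibly random continuous function; see~\cite[Definition 1.7, Theorem 1.8 and Proposition 1.9]{dg-uniq}. The metric for a GFF on a domain is defined from the first two properties.
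\begin{enumerate}[(L1)]
\item The lengths of paths in a deterministic open set are determined by the restriction of $h$ to that set.
\item Almost surely, for each continuous $f$, the $D_{h+f}$-length of a path is the integral of $e^{\xi f}$ with respect to its $D_h$-length. So $L_h(P)+\min_Pf\le L_{h+f}(P)\le L_h(P)+\max_Pf$.
\item If $\sigma$ is a similarity of $\BB C$ with ratio $r$, then a.s.\ $L_h(\sigma(P))=L_{h\circ\sigma}(P)+Q\log r$ for all $P$. The proof of~\cite[Proposition 1.9]{dg-uniq} covers reflections as well as rotations.
\item $Q(\xi)$ is positive, non-increasing, and tends to 0 as $\xi\to\infty$~\cite[Proposition 1.1]{dg-tight}.
\item $D_h$ is a lower semicontinuous length metric, and the Euclidean metric is locally H\"older continuous with respect to it. A fixed point is a.s.\ surrounded by loops of arbitrarily small diameter and $D_h$-length~\cite[Propositions 1.10, 1.11 and 1.13]{pfeffer}.
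\end{enumerate}
By (L5) and the Arzel\`a--Ascoli theorem, as in~\cite[Lemma 5.5]{dg-conf}, the infimum $L(A,B;F)$ is attained when $A,B,F$ are compact and it is finite. If a simple path or loop $P$ is contained in the union of paths $P_1,\dots,P_m$, then
\begin{equation}\label{eqn-union}
L(P)\le\max_iL(P_i)+\xi^{-1}\log m .
\end{equation}

\subsection{Results from prior work}

The following is contained in~\cite[Theorems 1, 2 and 3]{als-exc}. The conformal invariance comes from the construction of the clusters from CLE$_4$ and first passage sets in~\cite[Section 3]{als-exc}.

\begin{thm}[\cite{als-exc}]\label{thm-als}
The clusters $(\mcl C_k)_{k\ge1}$ of $h^G$, listed by decreasing diameter, and their signs are measurable functions of $h^G$ which commute with conformal maps. They are pairwise disjoint continua in $G$ of zero area, and their diameters tend to zero. They have the law of the closures of the clusters of a critical Brownian loop soup, and the outer boundaries of the outermost ones form a CLE$_4$. Given the clusters, the signs are i.i.d.\ and symmetric.

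Suppose that zero-boundary metric graph GFFs on lattice approximations of $G$ are coupled so as to converge a.s.\ to $h^G$ in a Sobolev space of negative index. Then for each $k$, their $k$th sign cluster converges in probability to $\mcl C_k$ for the Hausdorff distance, together with its sign.
\end{thm}

Write $h_r(z)$ for circle averages. The next lemma is a special case of~\cite[Lemma 3.1]{gm-local}; see also~\cite[Lemma 2.12]{dg-conf}.

\begin{lem}[\cite{gm-local}]\label{lem-iterate}
Let $0<\mu_1<\mu_2<1$ and $a>0$. There are $p<1$ and $C>0$ with the following property. Suppose that $r_{k+1}\le\mu_1r_k$, and that for each $k$ we have an event of probability at least $p$ which is determined by $h-h_{r_k}(0)$ on $\BB A_{\mu_1r_k,\mu_2r_k}(0)$. Then the probability that none of the first $n$ events occurs is at most $Ce^{-an}$.
\end{lem}

Let $(\cdot,\cdot)_\nabla$ be the Dirichlet inner product. By the Cameron--Martin theorem, for $f\in C_c^\infty(G)$ the law of $h^G+f$ has density $\exp((h^G,f)_\nabla-\frac12(f,f)_\nabla)$ with respect to the law of $h^G$. An event which is invariant under all such shifts has probability 0 or 1. Multiplying a harmonic function by a cutoff and applying the Cauchy--Schwarz inequality gives the following.

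\begin{lem}\label{lem-cm}
Let $F\subset F'\subset G$ be compact, with $F$ in the interior of $F'$. Let $\frk h,\frk h'$ be harmonic on $G$ and bounded by $N$ on $F'$. For each event $\mcl E$ determined by the field on $F$,
\[
\BB P[h^G+\frk h\in\mcl E]\le C\,\BB P[h^G+\frk h'\in\mcl E]^{1/2},
\]
where $C$ depends only on $N$ and on $(F,F',G)$ up to similarity.
\end{lem}

From now on, unless we say otherwise, \emph{$h$ is a whole-plane GFF plus an independent standard Gaussian constant}. On a fixed bounded set, its law is equivalent to the laws of the following fields: its image under a similarity, its sum with a smooth function, a zero-boundary GFF on a larger domain, and a whole-plane GFF normalized on a large circle. We use this without comment to transfer a.s.\ statements, and statements whose probability tends to 1, between these fields.

\section{Properties of the height}\label{sec-height}

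In this section we prove Proposition~\ref{prop-limit} and the properties of $M$ which we need later. Everything rests on the following comparison.

\begin{lem}\label{lem-transfer}
Let $G'\subset G$ be domains, possibly equal, and write $h^G=h^{G'}+\frk h$ on $G'$ with $\frk h$ harmonic. Fix $f\in C_c^\infty(G)$ and $f'\in C_c^\infty(G')$. Almost surely, the following holds for every continuum $K\subset G'$. If $\frk h+f>f'$ on $K$ and $K$ is negative for $h^G+f$, then $K$ is negative for $h^{G'}+f'$. If $\frk h+f<f'$ on $K$, the converse implication holds.
\end{lem}
\begin{proof}
Take metric graph approximations $\varphi_n=\varphi_n'+\frk h_n$ of the Markov decomposition. Couple them so that $\varphi_n\to h^G$ and $\varphi_n'\to h^{G'}$ a.s., and $\frk h_n\to\frk h$ locally uniformly in $G'$. We interpolate $f$ and $f'$ linearly along edges.

The Cameron--Martin densities for the shift of $\varphi_n$ by $f$ converge in $L^1$ to the continuum density. So, by Theorem~\ref{thm-als}, the field $\varphi_n+f$ and its signed clusters converge jointly in law to $h^G+f$ and its signed clusters. The field converges a.s.\ and the limiting clusters are a function of the limiting field. Hence the clusters converge in probability. The same holds for $\varphi_n'+f'$. Pass to a subsequence along which all of these convergences hold a.s.

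Suppose that $\frk h+f>f'$ on $K$ and that $K$ lies in a negative cluster $\mcl C$ of $h^G+f$. For small $\delta$ and large $n$ we have $\varphi_n+f>\varphi_n'+f'$ on $K^{2\delta}$. Each $z\in K$ is a limit of points $z_n$ in the discrete clusters which approximate $\mcl C$. Each $z_n$ is the starting point of a path in $K^{2\delta}$ of diameter $\delta$ on which $\varphi_n+f\le0$. So $z_n$ lies in a negative cluster of $\varphi_n'+f'$ of diameter at least $\delta$. It follows that $K$ is covered by the finitely many negative clusters of $h^{G'}+f'$ of diameter at least $\delta$. These are disjoint and compact, so one of them contains $K$. The converse is proved in the same way.
\end{proof}

By Lemma~\ref{lem-transfer}, $M$ does not depend on $\mcl D$ or $G$. Replacing $\mcl D$ by $\mcl D+g$, we also see that for fixed $g\in C_c^\infty(G)$, the function $M_{h^G+g}$ is a.s.\ what one gets by applying the measurable map $h^G\mapsto M_{h^G}$ to the field $h^G+g$. Conformal invariance follows from Theorem~\ref{thm-als}. Finally, suppose that $f_n\in\mcl D$ satisfy $f_n<g-u$ on $K$ and $f_n\to g-u$ uniformly on $K$. Then Lemma~\ref{lem-transfer} gives
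\begin{equation}\label{eqn-M-char}
M_{h^G+g}(K)\le u\quad\Longleftrightarrow\quad K\text{ is negative for }h^G+f_n\text{ for every }n.
\end{equation}
We call a continuum \emph{$u$-open} if its height is at most $u$.

\begin{lem}\label{lem-M}
The following hold a.s.
\begin{enumerate}[(i)]
\item Sub-continua of $u$-open continua are $u$-open. So are unions of two intersecting $u$-open continua, and continua which are Hausdorff limits of $u$-open continua.
\item $M_h(K)+\min_Kf\le M_{h+f}(K)\le M_h(K)+\max_Kf$ for all continuous $f$ and all $K$.
\item The heights of the continua in a fixed open set are determined by $h$ on that set.
\item $M(\aro A)<\infty$ for every annulus $A$. For each compact $F$ and each $\delta>0$, the height is bounded below on the continua in $F$ of diameter at least $\delta$.
\item $\limsup M(\acr\BB A_{2^n,2^{n+1}}(0))=\infty$, both as $n\to\infty$ and as $n\to-\infty$.
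\end{enumerate}
\end{lem}
\begin{proof}
Assertion (ii) is immediate from the definition. Assertion (i) follows from~\eqref{eqn-M-char}, since clusters are disjoint and only finitely many exceed a given diameter. For the same reason, $K$ is $u$-open as soon as all of its sub-continua of diameter at most $\delta$ are. Indeed, $K$ is covered by those whose diameter lies in $[\delta/2,\delta]$. Heights in a small disk are determined by the field in that disk, so (iii) follows.

By (ii), the events $\{M(\aro A)<\infty\}$ and $\{M(\acr A)>-\infty\}$ are invariant under smooth shifts, so each has probability 0 or 1. The first has positive probability, since a loop of the soup can wind around $A$ and belong to a negative cluster. The union of the clusters of diameter at least $\delta$ is closed and has zero area. So there is a deterministic annulus which, with positive probability, is crossed by no cluster. The second event therefore holds a.s.\ for this annulus, and for each annulus similar to it. Every continuum in $F$ of diameter at least $\delta$ crosses one of finitely many such annuli. This proves (iv).

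The law of $M(\acr\BB A_{r,2r}(0))-h_r(0)$ does not depend on $r$, and $h_r(0)$ is centered Gaussian with variance at least $|\log r|$. So each event in (v) has probability at least $1/2$. Each is invariant under adding constants and compactly supported smooth functions, so it has probability 1.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-limit}]
Only the statements about $D_h^\infty$ remain. The ultrametric inequality follows from Lemma~\ref{lem-M}(i). Positivity follows from (iv), and so does the finiteness of distances between disks, by chaining. By (v), the $u$-open continua which meet a bounded set are uniformly bounded. So (i) gives lower semicontinuity. The last assertion follows from (v) with $n\to-\infty$.
\end{proof}

\begin{lem}\label{lem-finite}
Fix $u\in\BB R$ and a circle. The following hold a.s.
\begin{enumerate}[(i)]
\item A continuum in $G$ is 0-open for $h^G$ if and only if it is negative for $h^G$.
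\item Let $F$ be compact and let $\rho,\delta>0$. There are finitely many disjoint $u$-open continua in $F^\rho$ such that each $u$-open continuum in $F$ of diameter at least $\delta$ is contained in one of them.
\item Each $u$-open continuum for $h$ is contained in a maximal one, and each maximal one which meets the circle contains points on both sides of it. Each negative cluster of $h^G$ which meets the circle also contains points on both sides of it.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Negative continua are 0-open by Lemma~\ref{lem-transfer}. Conversely, let $\chi\in C_c^\infty(G)$. As $s\to0$, the law of $h^G+s\chi$ converges in total variation to that of $h^G$. By Lusin's theorem,
\begin{equation}\label{eqn-lusin}
\text{the $k$th signed cluster of $h^G+s\chi$ converges in probability to that of $h^G$.}
\end{equation}
A 0-open continuum $K\subset\{\chi=1\}$ is negative for $h^G+s\chi$ for all rational $s<0$. Letting $s\to0$ along a suitable sequence shows that $K$ is negative for $h^G$.

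(ii) It suffices to treat countably many deterministic choices of $(F,\rho,\delta)$. By absolute continuity we can take $u=0$ and work with $h^G$ for a large $G$. Let $g\in C_c^\infty(G)$ be non-negative, vanish on $F$, and equal 1 on $F^\rho\setminus F^{\rho/2}$. By Lemma~\ref{lem-M}(ii) and (iv), for large integers $N$ no 0-open continuum for $h^G+Ng$ meets both $F$ and the complement of $F^\rho$. By (i), the negative clusters of $h^G+Ng$ which meet $F$ and have diameter at least $\delta$ are as required.

(iii) By (ii) and Lemma~\ref{lem-M}(v), maximal $u$-open continua exist and there are countably many of them. Let $z$ be the center of the circle. Consider the event that $r$ is the minimum or the maximum of $|\cdot-z|$ on one of them. It has probability zero for all but countably many $r>0$. Scaling about $z$ preserves null events, so it has probability zero for all $r>0$. Maximality of a continuum is a local property, so the statement for $h^G$ follows from (i) and absolute continuity.
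\end{proof}

\section{Tightness uniformly in \texorpdfstring{$\xi$}{xi}}\label{sec-tight}

Let $W$ be a white noise on $\BB C\times(0,\infty)$. Let $\mathsf k\ge0$ be smooth, radial and supported in $B_{1/100}(0)$, with $\int\mathsf k^2=1$. Put $r_k:=3^{-k}$ and
\[
\phi_k(x):=\int_{r_{k+1}}^{r_k}\int_{\BB C}t^{-3/2}\,\mathsf k\big((x-y)/t\big)\,W(dy,dt),\qquad \phi:=\sum_{k\ge0}\phi_k .
\]
We write $\phi_{<k}$ and $\phi_{\ge k}$ for the partial sums. The field $\phi_{\ge k}(r_k\,\cdot)$ has the law of $\phi$, and this law is invariant under isometries. Integrating over all $t>0$ instead gives a whole-plane GFF modulo additive constant, by Frullani's formula for the covariance. So we can couple $h$ and $\phi$ so that $h-\phi$ is continuous.

Until Section~\ref{sec-proofs}, we normalize $D^\xi$ so that 0 is a median of the $L_\phi$-distance in $[-1,1]^2$ between the left and right sides. The goal of this section is the following.

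\begin{prop}\label{prop-tight}
For each annulus $A$ and each $p>0$ there is $C$ such that for all $\xi\ge1$,
\[
\BB P\big[L_h^\xi(\aro A)\le C\text{ and }L_h^\xi(\acr A)\ge-C\big]\ge1-p .
\]
\end{prop}

No constant in this section depends on $\xi$.

\subsection{An RSW estimate}

For a closed rectangle $R$ with a chosen pair of opposite sides, let $T(R)$ be the $L_\phi$-distance in $R$ between these sides.

\begin{lem}\label{lem-rsw}
For each such $R$ there are $c,C>0$ with $\BB P[T(R)\le C]\ge c$ and $\BB P[T(R)\ge-C]\ge c$.
\end{lem}
\begin{proof}
\emph{Step 1: two functionals with the same properties.} A \emph{quad} $\frk q$ is a closed rectangle $R$ with two disjoint closed boundary arcs $I,J$. A crossing of $\frk q$ is a path in $R$ from $I$ to $J$. The dual quad $\frk q^*$ has the closures of the two complementary arcs. Put $T(\frk q):=L_\phi(I,J;R)$ and $T^*(\frk q):=-T(\frk q^*)$. We claim that both $X=T$ and $X=T^*$ have the following properties.
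\begin{enumerate}[(a)]
\item If the union of any crossings of $\frk q_1,\dots,\frk q_m$ contains a crossing of $\frk q$, then $X(\frk q)\le\max_iX(\frk q_i)+\log m$.
\item If $\frk q'$ and $\frk q''$ arise from $\frk q$ by splitting $J$ into two arcs $J',J''$ with a common endpoint, then $\min\{X(\frk q'),X(\frk q'')\}\le X(\frk q)+1$.
\item Events of the form $\{X(\frk q)\le u\}$, and their intersections, are positively correlated.
\item The law of $X$ is invariant under isometries. If $\BB P[X(\frk q)\le u]\ge p$ and $\lambda>0$, then $\BB P[X(\lambda\frk q)\le u+C]\ge p/2$, where $C$ depends only on $p$, $\lambda$ and the rectangle.
\end{enumerate}
For $T$, (a) is~\eqref{eqn-union} and (b) is obvious. To prove (a) for $T^*$, let $P$ be a simple crossing of $\frk q^*$. If no sub-path of $P$ crosses $\frk q_i^*$, then by planar duality $\frk q_i$ has a crossing disjoint from $P$. This cannot happen for all $i$, so $T(\frk q^*)\ge\min_iT(\frk q_i^*)$.

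To prove (b) for $T^*$, let $A',A''$ be the arcs of $\frk q^*$, labeled so that $A',J',J'',A''$ are consecutive. A crossing of $(\frk q')^*$ joins $A'$ to $J''\cup A''$, and a crossing of $(\frk q'')^*$ joins $A''$ to $J'\cup A'$. Either one of them crosses $\frk q^*$, or they intersect and their union does. Now use~\eqref{eqn-union}.

Since $\mathsf k\ge0$, (L2) shows that $T$ is increasing in $W$ and $T^*$ is decreasing. So (c) follows by conditioning on the $W$-masses of finitely many cells, applying the Harris inequality, and passing to the limit. For (d), note that $\phi(\lambda\,\cdot)$ differs from a copy of $\phi$ by a smooth stationary Gaussian field, and apply (L2), (L3) and (L4).

\emph{Step 2: crossing a long rectangle.} We follow~\cite[Section 2]{tassion}. Let $\mathsf H(a,b)$ be the square $[-1,1]^2$ with its left side and the arc $\{1\}\times[a,b]$. By our normalization, (b) and symmetry, $\BB P[X(\mathsf H(0,1))\le1]\ge1/4$. Call $\alpha\in\{(0.9)^i:i\ge0\}$ \emph{good} if $\BB P[X(\mathsf H(0,\alpha))\le2]\ge1/8$.

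Suppose first that there is a smallest good $\alpha$. By (b), $\BB P[X(\mathsf H(0.9\alpha,1))\le2]\ge1/8$. Take this quad, its three reflections in the axes, and the square crossed from top to bottom. Scale all five by $2/3$. Their crossings form a connected subset of $[-2/3,2/3]^2$ which touches each vertical side at an ordinate at least $0.6\alpha$ and at an ordinate at most $-0.6\alpha$.

Translate $\mathsf H(0,\alpha)$ by $(-1/3,-\alpha/2)$. A crossing of it starts on the line $\{x=-4/3\}$, stays in $\{x\le2/3\}$, and ends in $\{2/3\}\times[-\alpha/2,\alpha/2]$. So it meets the connected set above. The same holds for its mirror image in the vertical axis. Together the seven crossings contain a crossing of an $\frac83\times\frac{13}6$ rectangle in the long direction. By (a), (c) and (d), $X\le C$ for this rectangle with probability at least $c$.

Suppose instead that there are arbitrarily small good $\alpha$. Then with probability at least $1/64$, we have $X\le2$ for $\mathsf H(0,\alpha)$ and for its mirror image in $\{x=1\}$, simultaneously for all $\alpha$. We claim that $X\le4$ for the long crossing of $[-1,3]\times[-1,1]$ on this event. For $T$, join the two crossings by a short loop around $(1,0)$, using (L5). For $T^*$, suppose that there is a top-bottom crossing $P$ with $L(P)<-2$. Using such a loop, we can take $P$ to be simple and to avoid $(1,0)$. It then avoids $\{1\}\times[0,\alpha]$ for small $\alpha$. Both quads have crossings disjoint from $P$, and joining them along this segment gives a contradiction.

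In both cases, a rectangle of aspect ratio at least $16/13$ has $X\le C$ in the long direction with probability at least $c$. Gluing copies of it with crossings of squares, and scaling, gives the same for every rectangle. The cases $X=T$ and $X=T^*$ are the two assertions of the lemma.
\end{proof}

Each annulus $A$ contains finitely many rectangles whose long crossings always form a circuit. As in the proof of (a), $L_\phi(\aro A)$ is at most the largest of their long crossing values plus a constant, and $L_\phi(\acr A)$ is at least the smallest of their short crossing values. By (c),
\begin{equation}\label{eqn-rsw}
\BB P[L_\phi(\aro A)\le C]\ge c\qquad\text{and}\qquad\BB P[L_\phi(\acr A)\ge-C]\ge c .
\end{equation}

\subsection{A self-improving variance bound}

For $s>0$, let $\chi_s$ be the continuous function with $\chi_s(0)=0$ and $\chi_s'(t)=\one\{s/4\le|t|\le s/2\}$. The next lemma says that fluctuations of size at most $s$ are in fact much smaller than $s$.

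\begin{lem}\label{lem-var}
There is a universal $p_0>0$ with the following property. For each rectangle $R$ and each $\eta>0$ there is $s_0$ such that if $s\ge s_0$ and
\begin{equation}\label{eqn-hyp}
\BB P\big[L_\phi(\aro\BB A_{1,2}(0))\le s,\ L_\phi(\acr\BB A_{1,2}(0))\ge-s\big]\ge1-p_0,
\end{equation}
then $\operatorname{Var}\chi_s(T(R))\le\eta s^2$.
\end{lem}
\begin{proof}
Write $T=T(R)$. Choose a minimizing crossing $P$ measurably, and let $\mu$ be its length measure, normalized to have mass 1.

\emph{Step 1: annuli control $\mu$.} Let $A$ be an annulus with inner disk $O$, whose diameter is less than a tenth of the shorter side of $R$. We claim that
\begin{equation}\label{eqn-mu}
\mu(O)=0\ \text{ if }L_\phi(\acr A)>T,\qquad\text{and}\qquad\mu(O)\le e^{\xi(L_\phi(\aro A)-T)} .
\end{equation}
The first claim is clear. For the second, let $\pi$ be a simple loop around $A$. One component of $R\setminus\ol{A\cup O}$ meets both marked sides of $R$. In $R$, the set $\pi\cap R$ separates this component from the convex set $R\cap O$. Since $R$ is simply connected, a single component $\pi'$ of $\pi\cap R$ separates them. So $\pi'$ meets the first marked side or the part of $P$ before it enters $O$. It also meets the second marked side or the part of $P$ after it last leaves $O$. By minimality, the length of $P$ between these two times is at most the length of $\pi$.

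\emph{Step 2: ordering the noise.} Fix $\zeta\in[0,1]^2$. The squares of \emph{level} $k\ge0$ are those of the grid $\zeta+r_k\BB Z^2$. Each has nine children, one of which is central. For a square $S$ of level $k$, let $W_S$ be the restriction of $W$ to $S\times(r_{k+1},r_k]$. It affects $\phi$ only on $S^+:=S^{r_k/100}$. Put
\[
m_S:=\one\{s/4\le|T|\le s/2\}\,\mu(S^+).
\]
The sum of $m_S$ over the squares of one level is at most 4. A Cameron--Martin shift of $W_S$ of norm 1 changes $\phi$ by at most $\sqrt{\log3}$. So, by (L2), the gradient of $\chi_s(T)$ with respect to $W_S$ has norm at most $\sqrt{\log 3}\,m_S$.

Let $k_0$ be a large even integer. Order the squares as follows. All squares of level less than $k_0$ come first. The others follow in depth-first order, with each square before its descendants and \emph{the central child last} among its siblings. Let $\mcl F_S$ be generated by $W_S$ and the noise in the later squares. Every finite set of squares has a first element. Grouping the terms of the Hoeffding decomposition by their first square, and applying the Gaussian Poincar\'e inequality in $W_S$ to $\BB E[\chi_s(T)\,|\,\mcl F_S]$, gives
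\begin{equation}\label{eqn-poincare}
\operatorname{Var}\chi_s(T)\le(\log3)\sum_S\BB E\big[\BB E[m_S\,|\,\mcl F_S]^2\big].
\end{equation}
The levels below $k_0$ contribute at most $Ck_0$. We give two bounds for a square $S$ of level $k\ge k_0$.

\emph{Step 3: annuli which precede $S$.} For a square $S'$ of level $j$ with center $z'$, consider the event that
\begin{gather*}
L_{\phi_{\ge j}}(\aro\BB A_{0.3r_j,\,0.33r_j}(z'))\le Q\log r_j+C\quad\text{and}\\
L_{\phi_{\ge j}}(\acr\BB A_{0.37r_j,\,0.4r_j}(z'))\ge Q\log r_j-C .
\end{gather*}
The two conditions are independent, so by~\eqref{eqn-rsw} the event has probability at least some $c_0>0$. It is determined by $W_{S'}$ and the noise in the non-central children of $S'$ and their descendants.

Let $n(S)$ be the number of ancestors $S'$ of $S$, of level in $[k_0/2,k_0)$, whose central child contains $S$. The events for these ancestors are independent of each other and of $\mcl F_S$, and their annuli surround $S^+$. Consider also the event that $\sum_{j<k_0}\sup_{R^1}|\phi_j|+Q(1)k_0\log3+C\le s/8$. It is independent of $\mcl F_S$, and its probability tends to 1 as $s\to\infty$. If it occurs together with the event for one of these ancestors, then $m_S\le e^{-s/8}$ by~\eqref{eqn-mu}. So
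\begin{equation}\label{eqn-first}
\BB E[m_S\,|\,\mcl F_S]\le(1-c_0)^{n(S)}+o_s(1),
\end{equation}
where $o_s(1)\to0$ as $s\to\infty$ at a rate depending only on $k_0$ and $R$. The measure $\mu$ does not depend on $\zeta$. If we average over a uniform $\zeta$, then for each level $k\ge k_0$,
\begin{equation}\label{eqn-average}
\int\sum_{S\text{ of level }k}\mu(S^+)(1-c_0)^{n(S)}\,d\zeta\le2(1-c_0/9)^{k_0/2}.
\end{equation}

\emph{Step 4: confinement of the coarse field.} Let $z$ be the center of $S$ and put $Y_j:=\phi_{<j}(z)+Q\log r_j$. Call $j$ \emph{typical} if
\[
L_\phi(\aro\BB A_{r_j,2r_j}(z))\le Y_j+2s\qquad\text{and}\qquad L_\phi(\acr\BB A_{r_j,2r_j}(z))\ge Y_j-2s .
\]
This holds if the event in~\eqref{eqn-hyp} occurs for $\phi_{\ge j}(z+r_j\,\cdot)$ and $\operatorname{osc}_j:=\sup_{B_{2r_j}(z)}|\phi_{<j}-\phi_{<j}(z)|\le s$. The former events are independent for different $j$. Moreover,
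\[
\sum_{j\le k}\operatorname{osc}_j\le\sum_{i<k}r_i\sup_{B_{2r_i}(z)}|\nabla\phi_i|,
\]
and the summands on the right are i.i.d.\ with Gaussian tails. So, if $p_0$ is small and $s$ is large, then with probability at least $1-C100^{-k}$ at least $k/4$ of the indices $j\in[k/2,k]$ are typical. Let $\mcl G_k$ be the event that this holds for every $S$ of level $k$ with $S^+\cap R\ne\emptyset$. Then $\BB P[\mcl G_k^c]\le C2^{-k}$.

Put $\lambda_k:=3s+k^{1/4}$. If some typical $j\in[k/2,k]$ has $|Y_j|>\lambda_k$, then $m_S\le e^{-k^{1/4}}$ by~\eqref{eqn-mu}. Let $N$ be the number of $j\le k$ with $|Y_j|\le\lambda_k$. Condition on all of the noise except that in the ancestors of $S$, all of which precede $S$. Then $Y$ has independent Gaussian increments whose variances are bounded below. So from any time and any position, the expected number of visits of $Y$ to $[-\lambda_k,\lambda_k]$ up to time $k$ is at most $C\lambda_k\sqrt k$. By the Markov property, the conditional expectation of $N^8$ is at most $8!(C\lambda_k\sqrt k)^8$. Applying Markov's inequality to the event $\{N\ge k/4\}$, we get
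\begin{equation}\label{eqn-second}
\BB E[m_S\one_{\mcl G_k}\,|\,\mcl F_S]\le C(s^8k^{-4}+k^{-2}).
\end{equation}

\emph{Step 5: conclusion.} In~\eqref{eqn-poincare}, split $m_S$ according to whether $\mcl G_k$ occurs. By Jensen's inequality, $\mcl G_k^c$ contributes at most $C2^{-k}$ at level $k$. For the other part, bound one of the two factors by~\eqref{eqn-first} or~\eqref{eqn-second}, sum over $S$, and average over $\zeta$ using~\eqref{eqn-average}. With $\beta:=(1-c_0/9)^{k_0/2}+o_s(1)$, this gives
\[
\operatorname{Var}\chi_s(T)\le Ck_0+C\sum_{k\ge k_0}\min\{\beta,s^8k^{-4}\}\le Ck_0+C\beta^{3/4}s^2 ,
\]
where $C$ depends only on $R$. Now take $k_0$ large and then $s$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-tight}]
Let $p\le p_0$. Let $s$ be the smallest positive integer for which the event in~\eqref{eqn-hyp} has probability at least $1-p$. We claim that $s$ is bounded independently of $\xi$.

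Suppose that $s$ is large. The event for $s-1$ fails with probability greater than $p$. By the comparison before~\eqref{eqn-rsw}, some rectangle $R$ from a fixed finite family satisfies $\BB P[T(R)\ge s/2]\ge cp$ or $\BB P[T(R)\le-s/2]\ge cp$. Together with Lemma~\ref{lem-rsw}, this gives $\operatorname{Var}\chi_s(T(R))\ge c'ps^2$. This contradicts Lemma~\ref{lem-var} once $s$ exceeds a constant depending on $p$.

The proposition thus holds for $\phi$ and $\BB A_{1,2}(0)$. It extends to $h$ and to similar annuli by (L2) and (L3), and then to all annuli by covering with small annuli and chaining.
\end{proof}

\section{Comparing lengths and heights}\label{sec-compare}

Fix an ultrafilter $\mcl U$ on $[1,\infty)$ which contains every half-line $[a,\infty)$. We say that a family of events indexed by $\xi$ is \emph{likely} if its probability tends to 1 along $\mcl U$. A family which is likely for every such $\mcl U$ has probability tending to 1 as $\xi\to\infty$. The ultrafilter only saves us from passing repeatedly to subsequences.

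\subsection{The optimal constant}

\begin{defn}
A number $\kappa$ is \emph{admissible} if for every triple $(E_1,E_2,F)$ and every $\rho>0$, it is likely that
\[
L(E_1^\rho,E_2^\rho;F^\rho)\le M(E_1,E_2;F)+\kappa+\rho .
\]
\end{defn}

\begin{lem}\label{lem-kappa}
There is a smallest admissible number $\kappa\in\BB R$.
\end{lem}
\begin{proof}
We use the covering argument of~\cite{gm-local}. Consider the event
\[
L(\aro\BB A_{r,2r}(z))<M(\acr\BB A_{r,2r}(z))+C .
\]
It is determined by the field near the annulus, modulo additive constant. By Proposition~\ref{prop-tight}, Lemma~\ref{lem-M}(iv) and (L3), its probability is close to 1 when $C$ is large, uniformly in $z$, $r\le1$ and $\xi$. By Lemma~\ref{lem-iterate} and a union bound, we can fix $C$ so that the following has probability tending to 1 as $\ep\to0$, uniformly in $\xi$. For each $z\in\ep^2\BB Z^2\cap F^1$, the event occurs for some $r\in[\ep^2,\ep]$.

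Let $K\subset F$ be a continuum which meets $E_1$ and $E_2$. It is covered by the inner disks of these annuli, and for small $\ep$ it crosses each annulus whose inner disk it meets. So each such annulus contains a loop with $L\le M(K)+C$. By chaining and~\eqref{eqn-union}, there is a path in $F^{4\ep}$ from $E_1^{4\ep}$ to $E_2^{4\ep}$ with $L\le M(K)+C+O(\xi^{-1}\log\ep^{-1})$. Hence $C$ is admissible.

The set of admissible numbers is closed. It is bounded below, by Proposition~\ref{prop-tight} and the finiteness of $M(E_1,E_2;F)$ when $F$ is a disk.
\end{proof}

From now on $\kappa$ is this number. Let $O$ be a closed disk, let $p^-,p^+$ be distinct points of $\bdy O$, and let $0<r<|p^+-p^-|/10$. For $u\in\BB R$ and $\delta_0>0$, we say that there is a \emph{shortcut} if
\begin{equation}\label{eqn-short}
L\big(\ol{B_r(p^-)},\ol{B_r(p^+)};O\big)\le u+\kappa-\delta_0\qquad\text{and}\qquad M\big(\ol{B_{2r}(p^-)},\ol{B_{2r}(p^+)};O^r\big)>u .
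\end{equation}

\begin{prop}\label{prop-no-short}
For every choice of $O,p^\pm,r,u,\delta_0$, it is likely that there is no shortcut.
\end{prop}

We prove Proposition~\ref{prop-no-short} in Section~\ref{sec-enhance}. In the rest of this section we deduce the main theorems from it.

\subsection{The matching lower bound}

\begin{lem}\label{lem-lower}
Let $F$ be compact, $u\in\BB R$ and $\rho>0$. It is likely that each path $P\subset F$ of diameter at least $\rho$ with $L(P)\le u+\kappa-\rho$ is contained in $K^\rho$ for some $u$-open continuum $K\subset F^\rho$.
\end{lem}
\begin{proof}
We first ignore the requirement that $K\subset F^\rho$. Let $F'$ be a large disk. By Lemma~\ref{lem-finite}(ii), there are disjoint $u$-open continua $K_1,\dots,K_n$ such that each $u$-open continuum in $F'$ of diameter at least $\rho/100$ lies in one of them. If $r<\rho/1000$ is small, then with probability close to 1 their mutual distances exceed $10r$. We work on this event.

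Let $P'$ be a sub-path of $P$ of diameter at least $\rho/2$. A \emph{contact point} of $P'$ is a point of $P'$ on the boundary of the smallest disk containing $P'$. Suppose that $x,y$ are contact points with $|x-y|\ge\rho/8$. Then there is a choice of $(O,p^\pm)$, from a finite deterministic family, such that $P'\subset O$, $|p^--x|\le r$ and $|p^+-y|\le r$. By Proposition~\ref{prop-no-short} with $\delta_0=\rho$, it is likely that no member of this family has a shortcut. In that case $x$ and $y$ are within distance $3r$ of the same $K_i$.

The contact points do not lie in an open half circle, so each one is at distance at least $\rho/4$ from another. Hence two contact points at distance less than $\rho/8$ are both at distance at least $\rho/8$ from a third. So all contact points of $P'$ are within $3r$ of a single continuum $K_{i(P')}$.

If sub-paths converge to $P'$, then every limit of their contact points is a contact point of $P'$. So $i(P')$ is locally constant. Each $P'$ can be enlarged continuously to $P$, so $i(P')=i(P)$. Every point of $P$ lies on a sub-path of diameter exactly $\rho/2$. Therefore $P\subset K_{i(P)}^\rho$.

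To get $K\subset F^\rho$, apply what we have proved to $h+Ng$, with $\rho/4$ in place of $\rho$. Here $g\ge0$ is smooth, vanishes on $F$ and equals 1 on $F^\rho\setminus F^{\rho/2}$. The resulting continuum is $u$-open for $h+Ng$, hence for $h$, and it meets $F^{\rho/4}$. By Lemma~\ref{lem-M}(iv), the probability that such a continuum can leave $F^\rho$ tends to 0 as $N\to\infty$.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec-proofs}

\begin{lem}\label{lem-sets}
Let $X,Y$ be disjoint sets, each a closed disk or the complement of an open disk. Then $L(X,Y;\BB C)\to M(X,Y;\BB C)+\kappa$ in probability along $\mcl U$.
\end{lem}
\begin{proof}
Fix $u$. Suppose that $M(X,Y;\BB C)<u$. By Lemma~\ref{lem-finite}(iii), some $u$-open continuum meets the interiors of $X$ and $Y$. So it meets two closed disks with rational parameters which lie in these interiors. Admissibility of $\kappa$ gives the upper bound.

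Suppose that $M(X,Y;\BB C)>u$, and say that $X$ is a disk. By Lemma~\ref{lem-M}(i) and (v), if $\rho$ is small and $F$ is a large disk, then no $u$-open continuum joins $X^\rho$ to $Y^\rho\cup(\bdy F)^\rho$. Applying Lemma~\ref{lem-lower} to paths from $X$ stopped on hitting $Y\cup\bdy F$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-paths}]
The difference $L-M$ is unchanged when a constant is added to the field. So Lemma~\ref{lem-sets} also holds for the GFF with average zero on the unit circle. For this field, the law of $M(\acr\BB A_{2,3}(0))$ is equivalent to each of its translates, since we can add a multiple of a bump function which equals 1 on the annulus. So it has a unique median $\frk m$. By Lemma~\ref{lem-sets}, the medians of $L(\acr\BB A_{2,3}(0))$ tend to $\frk m+\kappa$ along $\mcl U$.

Passing to the normalization of Theorem~\ref{thm-main} therefore subtracts $\kappa+o(1)$ from $L$. In that normalization, (a) and (b) are likely, by Lemmas~\ref{lem-kappa} and~\ref{lem-lower}. This holds for every $\mcl U$, which proves the theorem.
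\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The statement about disks follows from Lemma~\ref{lem-sets} in the same way. For the first statement, we may add a Gaussian constant to $h$, since this multiplies both metrics by the same factor. Every sequence of $\xi$'s tending to $\infty$ has a subsequence $\xi_n$ along which the following holds a.s. For each triple of rational disks and all rational $u$ and $\rho$, the conclusions of Theorem~\ref{thm-paths} hold for large $n$. We show that $d_n:=(D_h^{\xi_n})^{1/\xi_n}$ converges to $D_h^\infty$ on this event. Only pairs $z\ne w$ need attention.

Let $(z_n,w_n)\to(z,w)$, and suppose that $\liminf d_n(z_n,w_n)<e^u$ with $u$ rational. For small $\rho$ and infinitely many $n$, there is a path from $z_n$ to $w_n$ with $L\le u-\rho$. By Lemma~\ref{lem-M}(v) and (b), these paths stay in a fixed disk. By (b) again, there is a $u$-open continuum in a fixed disk which comes within $2\rho$ of both $z$ and $w$. Letting $\rho\to0$ and using Lemma~\ref{lem-M}(i) gives $D_h^\infty(z,w)\le e^u$.

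Conversely, apply (a) to rational disks shrinking to $z$ and $w$. A diagonal argument gives a sequence $(z_n,w_n)\to(z,w)$ with $\limsup d_n(z_n,w_n)\le D_h^\infty(z,w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-ball}]
Let $\mcl C$ be the claimed limit, which is a compact subset of $G$, and fix a small $\eta>0$. Choose a compact $F\subset G$ which contains $\mcl C^{\eta}$ with probability close to 1. By absolute continuity, Theorem~\ref{thm-paths} holds for $h^G$ on $F$.

By Lemmas~\ref{lem-M}(i) and~\ref{lem-finite}(i), for small $\rho$ no $\rho$-open continuum in $F^\rho$ joins $E^\rho$ to the complement of $\mcl C^{\eta/2}$. So by (b) with $u=\rho$, with high probability no path from $E$ with $L\le0$ leaves $\mcl C^\eta$. Replacing $\rho$ by $\rho/2$ in (b) and keeping $u$, the same holds for paths with $L\le\rho/2$. Hence the ball is contained in $\mcl C^\eta$.

Finitely many negative clusters of diameter at least $\eta$ meet $E$. By Lemma~\ref{lem-finite}(iii), each of them meets the interior of $E$. By~\eqref{eqn-lusin} with $\chi=1$ on $F$ and a small $s>0$, with high probability each of them is within Hausdorff distance $\eta$ of a $(-s)$-open continuum which meets the interior of $E$. Apply (a) to finitely many pairs of small disks. It shows that, with high probability, each point of these clusters is within $2\eta$ of the endpoint of a path from $E$ with $L<0$. Hence $\mcl C$ is contained in the $2\eta$-neighborhood of the ball.
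\end{proof}

\section{There are no shortcuts}\label{sec-enhance}

In this section we prove Proposition~\ref{prop-no-short}. We use the normalization of Section~\ref{sec-tight}. Suppose for contradiction that the probability of some shortcut event has a positive limit along $\mcl U$. By adding a constant to the field, we can assume that its level is 0. By Lemma~\ref{lem-M}(iv) and chaining, we can fix $b>0$ such that the limit stays positive if we add to~\eqref{eqn-short} the condition
\begin{equation}\label{eqn-b}
M\big(\ol{B_r(p^-)},\ol{B_r(p^+)};O\big)<b .
\end{equation}
From now on a \emph{shortcut} has level 0 and includes~\eqref{eqn-b}. Halve $\delta_0$. By (L3), (L4) and absolute continuity, every similar copy of $(O,p^\pm,r)$ then has a shortcut with a probability whose limit along $\mcl U$ is positive.

We will show that some number smaller than $\kappa$ is admissible. Section~\ref{sec-model} reduces this to a differential inequality, which is proved in Sections~\ref{sec-piv} and~\ref{sec-surgery}.

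\subsection{An enhanced percolation model}\label{sec-model}

Fix a triple $(E_1,E_2,F)$ with $E_1,E_2$ in the same component of $F$; for other triples there is nothing to prove. Fix a level $u$, and $\rho>0$ such that $E_1^\rho\cap E_2^\rho=\emptyset$. In this section we normalize $h$ on a large circle surrounding $F^{5\rho}$, so that the Markov property holds in every square that we consider.

To avoid boundary effects, we use the event $\Walls$ that the following hold.
\begin{itemize}
\item For $i=1,2$, some $(u-2)$-open continuum in $E_i^\rho$ meets $E_i$ and contains a circuit surrounding $E_i^{\rho/2}$.
\item Every continuum which meets both $F^\rho$ and the complement of $F^{2\rho}$ has height greater than $u+b+2$.
\end{itemize}

Let $\ep>0$ be small. A \emph{site} is a point $v\in\ep\BB Z^2$ with $B_\ep(v)\subset F^{4\rho}\setminus(E_1\cup E_2)$. Put $\mathsf W_v:=\ol{B_{\ep/100}(v)}$ and $A_v:=\BB A_{\ep/50,\ep/10}(v)$. Switch each site on independently with probability $t\in[0,1/2]$. We say that $\mathsf W_v$ is \emph{wired at level $y$} if $v$ is on and
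\begin{equation}\label{eqn-wired}
L(\aro A_v)\le y+\kappa+Q\log\ep\qquad\text{and}\qquad M(\aro A_v)<y+b .
\end{equation}
A \emph{chain at level $y$} is a finite sequence of $y$-open continua in $F^{4\rho}$ and disks wired at level $y$, in which consecutive members intersect. By Lemma~\ref{lem-M}(i) we can merge consecutive continua, and we can cut a chain where it first meets a closed set. Replacing each wired disk by a circuit in $A_v$ shows that
\begin{equation}\label{eqn-sandwich}
\text{a chain at level $y$ can be turned into a $(y+b)$-open continuum by changes in the disks $B_{\ep/10}(v)$.}
\end{equation}

Let $H$ be the infimum of the levels at which a chain joins $E_1$ to $E_2$. By (L2) and Lemma~\ref{lem-M}(ii),
\begin{equation}\label{eqn-H-lip}
H(h)+\min f\le H(h+f)\le H(h)+\max f .
\end{equation}
By Rademacher's theorem and the Cameron--Martin theorem, $H$ is a.s.\ differentiable along any fixed finite-dimensional space of bump functions. We write $\bdy_fH$ for its derivative in the direction $f$. It is linear in $f$, and $0\le\bdy_fH\le\max f$ when $f\ge0$.

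We need to compare $H$ with $M$ on the same realization of $h$, not just in law. For this we use a weight $\Psi$. It is a Lipschitz function of finitely many pairings of $h$ with smooth test functions, takes values in $(0,1]$, and is bounded away from 0.

Let $U$ be an independent random level with a smooth density $w$ supported in $[u-1,u+1]$, and put
\[
I:=\BB E[\Psi\,w(H)],\qquad \operatorname{err}:=\|w\|_\infty\,\BB E[\Psi\one_{\Walls^c}].
\]
Let $\Ess(v)$ be the event that a chain at level $U$ joins $E_1$ to $E_2$ when $v$ is on, but not when $v$ is off.

Below, the constants $c,C$ may depend on the shortcut fixed above. They do not depend on the triple, $u$, $\rho$, $\Psi$, $w$, $\ep$, $t$ or $\xi$. Errors $o(1)$ tend to zero as $\ep\to0$, uniformly in $t$, in $\xi$, and in $w$ with $\|w\|_\infty$ bounded.

\begin{prop}\label{prop-diff}
There are $\delta\in(0,1)$, $C>0$ and a set $\Xi\in\mcl U$ such that for $\xi\in\Xi$,
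\[
\sum_v\BB E[\Psi\one_{\Ess(v)}]\ge\delta I-C\operatorname{err}-o(1).
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop-no-short}, assuming Proposition~\ref{prop-diff}]
\emph{Step 1: the enhancement lowers the threshold.} Let $U_0$ have a fixed smooth density supported in $[u,u+\delta/4]$. Put $\Phi(t):=\BB E[\Psi\one\{H\le U_0-\delta t\}]$, where sites are on with probability $t$. By Russo's formula and Proposition~\ref{prop-diff} with $U=U_0-\delta t$,
\[
\Phi'(t)=\sum_v\BB E[\Psi\one_{\Ess(v)}]-\delta I\ge-C\operatorname{err}-o(1).
\]
Let $\mcl X:=\{M(E_1,E_2;F)\le u\}\cap\Walls$. Then $\Phi(0)\ge\BB E[\Psi\one_{\mcl X}]$. At $t=1/2$ we have $\Phi(1/2)\le\BB E[\Psi\one\{H\le u-\delta/4\}]$. Hence, for $t=1/2$,
\[
\BB P\big[\mcl X\cap\{H>u-\delta/4\}\big]\le C'\,\BB E|\Psi-\one_{\mcl X}|+o(1),
\]
where $C'$ does not depend on $\Psi$. The event $\mcl X$ is determined by $h$ and does not depend on $\xi$. So we can make the right side as small as we like, uniformly in $\xi\in\Xi$, by choosing first $\Psi$ and then $\ep$.

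\emph{Step 2: from chains to paths.} Fix such an $\ep$. Apply the admissibility of $\kappa$ to every triple consisting of $F^{4\rho}$ and two of the disks $E_1,E_2,\mathsf W_v$, with error $\min\{\ep/200,\delta/100\}$. There are finitely many such triples, so it is likely that all of these bounds hold.

Suppose that they do and that $H\le u-\delta/4$. Take a chain at a level just above $u-\delta/4$ which uses each wired disk at most once, with consecutive continua merged. Replace each continuum by the path given by admissibility. Replace each wired disk by a loop around $A_v$ given by~\eqref{eqn-wired}, noting that $Q\log\ep\le0$. Each path meets the adjacent loops. The number of pieces is bounded in terms of $\ep$. So for large $\xi$, \eqref{eqn-union} gives
\begin{equation}\label{eqn-improved}
L(E_1^\rho,E_2^\rho;F^{5\rho})\le u+\kappa-\delta/5 .
\end{equation}
With Step 1, this shows that it is likely that $\mcl X$ implies~\eqref{eqn-improved}.

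\emph{Step 3: removing the walls.} Let $g$ be a smooth function supported in $F^{3\rho}$ such that
\begin{itemize}
\item $g=-1$ on $(E_1\cup E_2)^{0.9\rho}$ and $g=1$ on $F^{2\rho}\setminus F^{1.5\rho}$;
\item $g\le0$ on $F$, and $g\ge0$ outside $(E_1\cup E_2)^\rho$.
\end{itemize}
By Lemma~\ref{lem-M}(iv), the probability that $\Walls$ occurs for $h+Ng$ tends to 1 as $N\to\infty$. By absolute continuity, the conclusion of Step 2 holds for $h+Ng$. Adding $Ng$ does not increase $M(E_1,E_2;F)$ and does not decrease the left side of~\eqref{eqn-improved}. So for $h$ itself, it is likely that $M(E_1,E_2;F)\le u$ implies~\eqref{eqn-improved}.

The number $\delta$ does not depend on the triple, $u$ or $\rho$. Letting $u$ range over a fine grid shows that $\kappa-\delta/10$ is admissible. This contradicts the definition of $\kappa$.
\end{proof}

\subsection{Estimates for pivotal squares}\label{sec-piv}

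Let $S_m(v)$ be the closed square of side $3^m\ep$ centered at $v$. Its boundary lies at distance at least $0.4\ep$ from every disk $B_{\ep/10}(v')$ with $v'\in\ep\BB Z^2$. Let $\mcl F_m(v)$ be generated by $U$ and by the field and the switches outside the interior of $S_m(v)$. Let $\frk h_m$ be the harmonic part of $h$ in $S_m(v)$.

Let $Y:=F^{3\rho}\setminus(E_1\cup E_2)^{\rho/4}$ and let $V$ be the set of sites within distance $3\ep$ of $Y$. Let $J$ be the largest integer with $3^J\le\ep^{-1/2}$. For $v\in V$ and $m\le J$, let $\Piv_m(v)$ be the following event: using only chains at level $U$ which avoid the interior of $S_m(v)$, each of $E_1,E_2$ is joined to $S_m(v)$, but $E_1$ is not joined to $E_2$. This event belongs to $\mcl F_m(v)$ and increases with $m$. We often omit $v$.

Let $\Psi_v$ be the value of $\Psi$ after the zero-boundary part of $h$ in $S_J(v)$ is subtracted. It is $\mcl F_J(v)$-measurable. The pairing of this zero-boundary part with a test function is Gaussian with variance $O(\ep^2)$. So
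\begin{equation}\label{eqn-weight}
\BB P\big[\tfrac12\Psi\le\Psi_v\le2\Psi\text{ for all }v\in V\big]\ge1-O(\ep^{100}).
\end{equation}
For events $\mcl E(v)$, we write $\langle\mcl E\rangle:=\sum_{v\in V}\BB E[\Psi_v\one_{\mcl E(v)}]$.

\begin{lem}\label{lem-russo}
There is $c_1>0$ such that $\langle\Piv_1\rangle\ge c_1(I-\operatorname{err})-o(1)$.
\end{lem}
\begin{proof}
Let $f_v=f((\cdot-v)/\ep)$, $v\in\ep\BB Z^2$, be a smooth partition of unity, with $f$ supported in $(-1,1)^2$. Suppose that $\Walls$ occurs. Consider levels near $[u-1,u+1]$ and small perturbations of $h$. By~\eqref{eqn-sandwich}, a chain from $E_1$ stays in $F^{3\rho}$. So $E_1$ is joined to $E_2$ if and only if some chain in $Y$ joins $E_1^{\rho/2}$ to $E_2^{\rho/2}$. Since $\sum_{v\in V}f_v=1$ on $Y^\ep$, we get $\sum_{v\in V}\bdy_{f_v}H=1$ on $\Walls\cap\{w(H)>0\}$. By~\eqref{eqn-weight},
\[
I-\operatorname{err}\le2\sum_{v\in V}\BB E[\Psi_vw(H)\bdy_{f_v}H]+o(1).
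\]
Gaussian integration by parts gives
\[
\BB E[\Psi_vw(H)\bdy_{f_v}H]=-\BB E\big[\Psi_v\one\{H\le U\}(h,f_v)_\nabla\big].
\]
Given $\mcl F_1(v)$, the variable $(h,f_v)_\nabla$ is centered Gaussian with variance $(f,f)_\nabla$. Outside $\Piv_1(v)$, the indicator is determined by $\mcl F_1(v)$. So the right side is at most $C\,\BB E[\Psi_v\one_{\Piv_1(v)}]$.
\end{proof}

Being pivotal is a rare event, so the field near a pivotal square could a priori be atypical. The next lemma rules this out by a sum over scales, in the spirit of Kesten's separation argument~\cite{kesten}. Let
\[
\hat h_v:=h(v+\ep\,\cdot)-U .
\]
By (L3), the conditions~\eqref{eqn-wired} at level $U$ say that
\begin{equation}\label{eqn-wired-unit}
L_{\hat h_v}(\aro\BB A_{1/50,1/10}(0))\le\kappa\qquad\text{and}\qquad M_{\hat h_v}(\aro\BB A_{1/50,1/10}(0))<b .
\end{equation}

\begin{lem}\label{lem-palm}
For each $\eta>0$ there is $\eta'>0$ with the following property. Let $\mcl N$ be an event determined by a field on $[-27/2,27/2]^2$. Suppose that it has probability at most $\eta'$ for the whole-plane GFF plus a standard Gaussian constant. Then
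\[
\big\langle\Piv_1\cap\{\hat h_v\in\mcl N\}\big\rangle\le\eta I+o(1).
\]
\end{lem}
\begin{proof}
\emph{Step 1: tame scales.} Let $g_m=g_{m,v}$ be re-scaled copies of a fixed bump function with values in $[0,1]$, equal to 1 on $S_{m+1}$ and supported in the interior of $S_{m+2}$. Let $\Tame_m\in\mcl F_m$ be the event that
\begin{itemize}
\item $|\frk h_m-\frk h_m(v)|\le N_0$ on the concentric square of half the side of $S_m$;
\item $M(\aro S_{m+1}\setminus S_m)\le\frk h_m(v)+N_0$ and $M(\acr S_{m+1}\setminus S_m)\ge\frk h_m(v)-N_0$;
\item $|(h,g_m)_\nabla|\le N_0$.
\end{itemize}
This event is determined by the field modulo additive constant in a neighborhood of $S_{m+2}\setminus S_m$. Its probability does not depend on $m,v,\ep$, and tends to 1 as $N_0\to\infty$. From now on $m$ is a positive multiple of 5 with $m\le J-2$. By Lemma~\ref{lem-iterate}, we can fix $N_0$ so that
\begin{equation}\label{eqn-no-tame}
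\BB P[\text{none of }\Tame_5,\Tame_{10},\dots,\Tame_{m-5}\text{ occurs}]\le C3^{-10m}.
\end{equation}

\emph{Step 2: tame pivotal squares are counted by $I$.} Suppose that $\Piv_m\cap\Tame_m$ occurs. A $U$-open circuit in $S_{m+1}\setminus S_m$ would join the two chains, so there is none. On the other hand, these chains cross the annulus. By~\eqref{eqn-sandwich},
\begin{equation}\label{eqn-level}
\frk h_m(v)-N_0-b\le U\le\frk h_m(v)+N_0 .
\end{equation}
Put $s_0:=2N_0+b+1$. For the field $h-s_0g_m$ there is a $U$-open circuit in the annulus, so $H(h-s_0g_m)\le U$. For the field $h+s_0g_m$, no chain at level $U$ crosses the annulus. A chain from $E_1$ to $E_2$ would then avoid $S_m$ and be a chain for $h$. So $H(h+s_0g_m)\ge U$. Integrating over $U$,
\[
\BB E[\Psi_v\one_{\Piv_m\cap\Tame_m}]\le\int_{-s_0}^{s_0}\BB E\Big[\Psi_v\one\{|(h,g_m)_\nabla|\le N_0\}\,\big(w(H)\bdy_{g_m}H\big)(h+sg_m)\Big]\,ds .
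\]
The shift does not change $\Psi_v$, and its Cameron--Martin density is bounded on the event in the indicator. So the right side is at most $C\,\BB E[\Psi_vw(H)\bdy_{g_m}H]$. We have $\sum_vg_{m,v}\le9^{m+2}$. By~\eqref{eqn-H-lip} and~\eqref{eqn-weight},
\begin{equation}\label{eqn-tame-count}
\langle\Piv_m\cap\Tame_m\rangle\le C9^mI+O(\ep^{50}).
\end{equation}

\emph{Step 3: summing over the first tame scale.} Let $p_m$ be the probability that $h(v+\ep\,\cdot)-\frk h_m(v)\in\mcl N$. On $[-27/2,27/2]^2$, the law of this field depends only on $m$, and it is equivalent to the law in the statement. So for fixed $m$, $p_m\to0$ as $\eta'\to0$, uniformly in $\mcl N$.

Let $\mcl E_m$ be the event that $\hat h_v\in\mcl N$ and that none of $\Tame_5,\dots,\Tame_{m-5}$ occurs. It is determined by $h-U$ on $S_{m-1}$. On $\Piv_m\cap\Tame_m$, the harmonic part of $h-U$ is bounded on the half-size square, by~\eqref{eqn-level}. The harmonic part of $h-\frk h_m(v)$ is bounded there by $N_0$ with probability at least $1/2$. So Lemma~\ref{lem-cm} and~\eqref{eqn-no-tame} give
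\[
\BB P[\mcl E_m\,|\,\mcl F_m]\le C\min\{p_m^{1/2},3^{-5m}\}\qquad\text{on }\Piv_m\cap\Tame_m .
\]
The probability that no scale is tame is $O(3^{-10J})=O(\ep^5)$, and $\#V=O(\ep^{-2})$. Decompose according to the first tame scale, and use $\Piv_1\subset\Piv_m$ and~\eqref{eqn-tame-count}. This gives
\[
\big\langle\Piv_1\cap\{\hat h_v\in\mcl N\}\big\rangle\le CI\sum_m9^m\min\{p_m^{1/2},3^{-5m}\}+o(1).
\]
The sum tends to 0 as $\eta'\to0$, by dominated convergence.
\end{proof}

\subsection{Making a site essential}\label{sec-surgery}

We now turn a pivotal square into an essential site by adding a bump function. We use coordinates in which $v=0$ and $\ep=1$, and we work with the field $\hat h=\hat h_v$. So the level is 0, and ``open'' means 0-open. We have $S_1=[-3/2,3/2]^2$ and $S_2=[-9/2,9/2]^2$, and we write $\mathsf W=\mathsf W_0$ and $A=A_0$.

The idea is to lead the chains from $E_1$ and $E_2$ along low tubes to the two halves of a ring around $\mathsf W$, and to raise the field elsewhere in $S_2$. The two halves are separated by two shortcuts. So the ring is a cheap loop for $L$, but it is broken for $M$.

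\medskip\noindent\emph{The ring.} Fix two small similar copies $(O_i,p_i^\pm,r)$, $i=1,2$, of the shortcut configuration, placed near the points $(0,\pm1/20)$. We take the sets $O_i^{3r}$ to be disjoint and contained in $A$. Choose disjoint simple arcs $\gamma_\pm\subset A$ from $p_1^\pm$ to $p_2^\pm$, with $\gamma_-$ passing to the left of $\mathsf W$ and $\gamma_+$ to the right. We require that $\gamma_\pm$ meets $O_1\cup O_2$ only at its endpoints and avoids the disks $\ol{B_{2r}(p_i^\mp)}$. Together with the chords $[p_i^-,p_i^+]$, these arcs form a Jordan curve around $\mathsf W$. Put
\[
\Gamma_\pm:=\gamma_\pm\cup\ol{B_r(p_1^\pm)}\cup\ol{B_r(p_2^\pm)} .
\]
Let $\Short$ be the event that both copies have a shortcut for $\hat h$.

\medskip\noindent\emph{Separation.} Let $\Sep(a,a')$ be the following event. Any two open continua in $(\bdy S_2)^{0.2}$ of diameter at least $a$, at distance at most $10a'$ from each other, lie in a common open continuum in $(\bdy S_2)^{0.3}$. By Lemma~\ref{lem-finite}(ii), its probability tends to 1 as $a'\to0$ with $a$ fixed. Put
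\[
\Sep:=\Sep(0.1,a)\cap\Sep(a,\eta),\qquad\text{where }a<1/100\text{ and }\eta<a/10 .
\]
Let $\Harm$ be the event that the harmonic part of $\hat h$ in $S_1$ is bounded by $N_1$ on $B_1(0)$. Both events belong to $\mcl F_1$. By Lemmas~\ref{lem-russo} and~\ref{lem-palm}, we can fix $a,\eta,N_1$ so that
\[
\langle\Piv_1\cap\Sep\cap\Harm\rangle\ge\tfrac12c_1I-c_1\operatorname{err}-o(1).
\]

On $\Harm$, with conditional probability at least $1/2$ given $\mcl F_1$, the harmonic parts of $\hat h$ in the two disks $O_i^{3r}$ are bounded by a constant on $O_i^{2r}$. Given the field outside these disks, the two shortcut events are independent. Each has probability bounded below for a GFF, for all $\xi$ in some set $\Xi\in\mcl U$. By Lemma~\ref{lem-cm}, the same is true of their conditional probabilities when the harmonic parts are bounded. So there is $c_2>0$ such that for $\xi\in\Xi$,
\begin{equation}\label{eqn-with-short}
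\langle\Piv_1\cap\Sep\cap\Short\rangle\ge2c_2I-C\operatorname{err}-o(1).
\end{equation}

\medskip\noindent\emph{Bump functions.} Fix a finite $\eta$-net of $\bdy S_2$. Let $x_-',x_+'$ be net points at distance greater than $9a$, and put $D_\pm:=\ol{B_{2\eta}(x_\pm')}$. Let $\Lambda_\pm$ be the union of $\Gamma_\pm$, the disk $\ol{B_\eta(x_\pm')}$, an arc from $x_\pm'$ to $\gamma_\pm$ outside the ring, and an arc from $\gamma_\pm$ to $\mathsf W$ inside the ring. We choose these arcs to avoid $O_1^{2r}\cup O_2^{2r}$ and to lie in the interior of $S_2$ except at $x_\pm'$. We also arrange that $\Lambda_-\cup D_-$ is disjoint from $\Lambda_+\cup D_+$. Put
\[
\Lambda:=\Lambda_-\cup\Lambda_+,\qquad Z:=\Lambda\cup O_1\cup O_2 .
\]
By compactness, we can fix $\tau<\min\{r,\eta\}/10$ so small that for every such pair of net points:
\begin{enumerate}[(G1)]
\item $\Lambda_-^{4\tau}\cup D_-$ is disjoint from $\Lambda_+^{4\tau}\cup D_+$, and $\Gamma_\pm^\tau\subset A$;
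\item $\Lambda_\pm^{4\tau}\cap O_i^{4\tau}\subset B_{2r}(p_i^\pm)$ for $i=1,2$;
\item $Z^{4\tau}$ meets $(\BB C\setminus S_2)^{4\tau}$ only in the interiors of $D_-$ and $D_+$.
\end{enumerate}
Choose a smooth function $g$ such that
\begin{itemize}
\item $g=-1$ on $\Lambda^\tau$, and $g\ge0$ outside $\Lambda^{2\tau}$;
\item $g\le0$ on $O_1\cup O_2$ and outside the interior of $S_2$;
\item $g=1$ at the points of $S_2$ at distance at least $3\tau$ from $Z\cup\bdy S_2$.
\end{itemize}
This gives a finite family of functions, each supported in $S_2^{0.3}$.

Let $\Reg$ be the event that $|(\hat h,g)_\nabla|\le N$ for each $g$ in the family, and that each of the \emph{small annuli} $A'=\BB A_{\tau/10,\tau/5}(z)$, with $z\in\frac{\tau}{20}\BB Z^2\cap S_2^1$, satisfies
\[
L_{\hat h}(\aro A')<N+\kappa,\qquad M_{\hat h}(\aro A')<N,\qquad M_{\hat h}(\acr A')\ge-N .
\]
By Proposition~\ref{prop-tight} and Lemma~\ref{lem-M}(iv), the probability of this event for a GFF tends to 1 as $N\to\infty$, uniformly in $\xi$. By Lemma~\ref{lem-palm} and~\eqref{eqn-with-short}, we can fix $N$ so that
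\begin{equation}\label{eqn-all}
\langle\Piv_1\cap\Sep\cap\Short\cap\Reg\rangle\ge c_2I-C\operatorname{err}-o(1).
\end{equation}

\begin{lem}\label{lem-surgery}
Suppose that $\xi$ is larger than a constant and that $\Piv_1\cap\Sep\cap\Short\cap\Reg$ occurs. There is a function $g$ in the family such that $\Ess(v)$ occurs after we add $(N+1)g$ to $\hat h$ and switch off the 80 sites of $S_2$ other than $v$.
\end{lem}
\begin{proof}
We call the configurations before and after the change \emph{old} and \emph{new}. The change does not affect which disks outside $S_2$ are wired.

\emph{Step 1: choosing $g$.} By $\Piv_1$, there are old chains from $E_1$ and $E_2$ to points $x_-$ and $x_+$ of $\bdy S_2$ which avoid the interior of $S_2$. Their last members are open continua $K_\pm\ni x_\pm$ of diameter at least $0.4$. They are also new chains, since $g\le0$ on them. If $|x_--x_+|\le10a$, then $\Sep(0.1,a)$ would join them outside $S_1$, contrary to $\Piv_1$. So we can choose net points $x_\pm'$ within $\eta$ of $x_\pm$, with $|x_-'-x_+'|>9a$. Let $g$ be the corresponding function.

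\emph{Step 2: there is a new chain when $v$ is on.} A small annulus whose inner disk meets $\Lambda$ lies in $\{g=-1\}$. So for the new field it contains an open circuit, and a loop with $L\le\kappa-1$.

Chain these loops along $\Gamma_-$ and along $\Gamma_+$. The two shortcut paths have $L\le\kappa-\delta_0$ for the new field, since $g\le0$ on $O_1\cup O_2$. Each of them meets both unions of loops. So together these paths and loops contain a loop around $A$. The number of pieces is bounded in terms of $\tau$, so~\eqref{eqn-union} gives $L(\aro A)\le\kappa$ for large $\xi$. The same construction with the open circuits and~\eqref{eqn-b} gives $M(\aro A)<b$. By~\eqref{eqn-wired-unit}, $\mathsf W$ is wired when $v$ is on.

Chaining the open circuits along $\Lambda_\pm$ gives an open continuum which meets both $K_\pm$ and $\mathsf W$. So a new chain joins $E_1$ to $E_2$.

\emph{Step 3: there is no new chain when $v$ is off.} Suppose that there is one, and merge its consecutive continua. It has no wired disk in $S_2$. So each member which meets $S_2$ is an open continuum of diameter at least $0.4$. Such a continuum cannot cross a small annulus contained in $\{g=1\}$. Hence the chain lies in $Z^{4\tau}\cup(\BB C\setminus S_2)^{4\tau}$.

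Take a shortest sub-chain from $E_1\cup D_-$ to $E_2\cup D_+$, and cut its first and last members at these sets. By (G3), the result lies either in $Z^{4\tau}$ or in $(\BB C\setminus S_2)^{4\tau}$, and it avoids the interiors of $D_\pm$.

In the first case it is a single open continuum which meets $D_-$ and $D_+$. By (G1) it meets both $\Lambda_-^{4\tau}$ and $\Lambda_+^{4\tau}$. Cut it at these two sets. By (G2), we get a continuum in some $O_i^{4\tau}$ which meets $B_{2r}(p_i^-)$ and $B_{2r}(p_i^+)$. We have $g\ge0$ on it, so it is open for the old field. This contradicts the second condition in~\eqref{eqn-short}.

In the second case $g\ge0$ on the sub-chain, by (G3). So it is an old chain which avoids $S_1$. Suppose that it starts on $D_-$. Its first member reaches $D_+$, $E_2$ or a wired disk. So this member contains a continuum of diameter in $[a,2a]$ which meets $D_-$, and which is therefore within $3\eta$ of $x_-$. By $\Sep(a,\eta)$, this continuum is joined to $K_-$ by an old open continuum in $(\bdy S_2)^{0.3}$. The same applies if the sub-chain ends on $D_+$. In all cases we obtain an old chain from $E_1$ to $E_2$ which avoids $S_1$. This contradicts $\Piv_1$.
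\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-diff}]
The change in Lemma~\ref{lem-surgery} does not affect $\Psi_v$. There are finitely many choices of $g$, and on $\Reg$ the Cameron--Martin density of each shift is bounded above and below. Since $t\le1/2$, the 80 sites are all off with probability at least $2^{-80}$, independently of everything else. Hence
\[
\langle\Piv_1\cap\Sep\cap\Short\cap\Reg\rangle\le C\langle\Ess\rangle .
\]
Combining this with~\eqref{eqn-all} and~\eqref{eqn-weight} proves the proposition.
\end{proof}

\end{document}
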